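\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ }

\begin{document}

\title{Teichm\"uller's theorem for cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two points in the universal cover of the moduli space of smooth cubic surfaces lie on a unique complex geodesic. This four dimensional space is neither a symmetric domain nor a totally geodesic submanifold of a Teichm\"uller space. Its complex geodesics come from a $GL^+(2,\bR)$ action on the cotangent bundle, and the geodesic flow over moduli space is ergodic for a finite volume measure. The Teichm\"uller space $\cT_{1,3}$ and the flex locus of McMullen, Mukamel and Wright appear as fixed loci of finite groups.
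\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Initial context.}
A complex geodesic in a complex manifold is a holomorphic embedding of the unit disc that is isometric for the Kobayashi distances. By the theorems of Teichm\"uller and Royden \cite{Roy}, exactly one complex geodesic passes through any two distinct points of the Teichm\"uller space $\cT_{g,n}$. These discs are the projections of the orbits of a $GL^+(2,\bR)$ action on the cotangent bundle.

Totally geodesic submanifolds inherit this structure. The first one of dimension greater than one not arising from a covering construction was the flex locus in $\cM_{1,3}$ \cite{MMW}. Further surfaces were found in \cite{EMMW, Lam, AJ}. Arana-Herrera and Wright \cite{AHW} argued that such submanifolds should be treated as Teichm\"uller spaces in their own right, proved that they are hierarchically hyperbolic, and asked whether there are new ones of dimension at least three \cite[Question 10.1]{AHW}. This was recently settled in \cite{Jia}.

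\begin{theorem}[Jia]
A totally geodesic submanifold of $\cT_{g,n}$ of dimension at least three is the image of a whole Teichm\"uller space under a covering construction.
\end{theorem}

Apisa and Jia have since completed the classification \cite{AJ}. Thus a new space of Teichm\"uller type in dimension three or more cannot be found inside a Teichm\"uller space. We show that there is one elsewhere.

\subsection{New results.}
Let $\cM$ be the moduli space of marked smooth cubic surfaces, or equivalently of six ordered points of $\bP^2$ in general position. It is a smooth connected fourfold. Let $\cT$ be its universal cover, with the Kobayashi metric.

\begin{theorem}\label{T:main1}
The space $\cT$ is complete, and any two distinct points of $\cT$ lie on a unique complex geodesic. The exponential map at each point is a homeomorphism $\bC^4\to\cT$. Moreover, $\cT$ is not biholomorphic to a bounded symmetric domain, or to a totally geodesic submanifold of any $\cT_{g,n}$.
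\end{theorem}

In particular $\cT$ is not itself a Teichm\"uller space. That $\cT$ is contractible was known \cite{ACT2}.

A nonzero cotangent vector at a cubic surface $S$ determines a plane section of $S$. The singularities of this section play the role of the multiple zeros of a quadratic differential.

\begin{theorem}\label{T:main2}
There is a continuous $GL^+(2,\bR)$ action on the bundle of nonzero cotangent vectors to $\cM$ whose orbits project to the images of the complex geodesics of $\cT$. It has the following properties.
\begin{enumerate}
\item\label{I:strata} It preserves the singularity type of the plane section. Where the section is smooth, it is linear in period coordinates with values in $\bC^8$.
\item\label{I:ergodic} The Liouville measure on the unit cotangent bundle is finite and $SL(2,\bR)$ invariant, and the geodesic flow is ergodic.
\item\label{I:curves} For a dense set of cotangent vectors, the orbit projects into an algebraic curve in $\cM$.
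\end{enumerate}
\end{theorem}

Uniqueness of geodesics makes fixed loci totally geodesic. This explains the flex locus by a symmetry that is not visible in $\cT_{1,3}$.

\begin{corollary}\label{C:flex}
Cubic surfaces with an Eckardt point give totally geodesic copies of $\cT_{1,3}$ in $\cT$, each the fixed locus of an involution. The flex locus is covered by the fixed locus of a symmetric group $S_3$ containing such an involution. In particular it is totally geodesic.
\end{corollary}

\para{Additional context.}
The moduli space of cubic surfaces has a well known incomplete complex hyperbolic metric \cite{ACT1}, which we do not use. Our periods are those of a double cover of a plane quartic branched at four collinear points. The corresponding Prym varieties were studied by Casalaina-Martin and Zhang \cite{CZ}, who related them to cubic threefolds with an Eckardt point and to pairs consisting of a cubic surface and a plane. Cubic surfaces also occur as auxiliary objects in Lam's constructions \cite{Lam}.

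\para{Some comments on the proofs.}
Projecting $S$ from a point of a plane section turns a cotangent vector into a quadratic differential in genus three. The curve depends on the point, but the absolute periods and the area do not. The usual $GL^+(2,\bR)$ action has no reason to preserve the differentials arising in this way, so we do not have extremal quasiconformal maps to work with.

Instead we prove a version of the Hubbard--Masur theorem \cite{HM}: generic values of the real periods are realized exactly once over each point of $\cT$. The resulting extremal length functions show that geodesics are globally minimizing. The main work is near singular plane sections, where period coordinates break down. Our Schwarz lemma follows the method of Ahlfors and Royden. Our proof of ergodicity follows Masur and Veech \cite{Mas, Vee}, using Forni's computation of the variation of the Hodge norm \cite{For}.

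\para{Conventions.}
Dimensions are complex. The unit disc $\bD$ has the metric $|d\zeta|/(1-|\zeta|^2)$. We write $\cQ$ for the bundle of nonzero cotangent vectors to $\cT$ and $\pr:\cQ\to\cT$ for the projection. In local statements we do not distinguish $\cT$ from $\cM$. For classical facts on cubic surfaces and plane quartics see \cite[Chapters 6, 8, 9]{Dol}.

\section{Periods via plane quartics}

\subsection{Main results.}
Let $S=\{F=0\}$ be a smooth cubic surface. The tangent space $T_S\cM$ is the degree three part of the Jacobian ring of $F$. By Macaulay duality, each covector has the form
$$t(\dot F)=\Res\begin{bmatrix}L\dot F\\ \partial F\end{bmatrix}$$
for a unique linear form $L$. Here $\Res$ is the Grothendieck residue and $\partial F$ is the sequence of partial derivatives. For $t\neq0$ put $E_t=S\cap\{L=0\}$. This is a reduced plane cubic, and we call $t$ \emph{regular} if it is smooth. The singular covectors form the cone over the dual surface $S^\vee$, which is irreducible of degree $12$. For $e\in S$, let $W_e$ be the hyperplane of covectors with $L(e)=0$.

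Given $e$, choose coordinates $(x_1:x_2:x_3:z)$ with $e=(0:0:0:1)$ and
\begin{equation}\label{E:normal}
F=x_1z^2+2zQ(x)+G(x).
\end{equation}
Projection from $e$ is branched over the quartic $C_e=\{f=0\}$, where $f=Q^2-x_1G$. This quartic has one node for each of the at most three lines of $S$ through $e$, and is otherwise smooth. In particular it has a component that is not a line, and it is irreducible unless $e$ lies on three lines. The line $x_1=0$ cuts out twice the divisor $x_1=Q=0$ of asymptotic directions at $e$. These two directions are distinct when $e$ is not parabolic.

For $t\in W_e$ the form $L$ depends only on $x$, and we define a quadratic differential on $C_e$ by
\begin{equation}\label{E:q}
q_{t,e}=c_0\,x_1L\,(\Omega/df)^2 .
\end{equation}
Here $\Omega/df$ is the Poincar\'e residue, and $c_0\neq0$ is a universal constant fixed in Lemma \ref{L:residue}.

\begin{proposition}\label{P:norm}
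There is a continuous family of norms on the cotangent spaces of $\cM$ such that
$$\|t\|=\int_{C_e}|q_{t,e}|\qquad\text{for every } e\in E_t.$$
These norms are strictly convex, and differentiable away from zero.
\end{proposition}

We give $\cM$ and $\cT$ the dual Finsler metric, which is also strictly convex. In Section \ref{S:unique} we will see that it is the Kobayashi metric. For $t\neq0$, let $v(t)$ be the unique unit tangent vector with $t(v(t))=\|t\|$. It depends continuously on $t$, it determines $t$ up to a positive scalar, and the derivative of the norm at $t$ is $\tau\mapsto\Re\tau(v(t))$.

Let $\theta$ be the tautological holomorphic one-form on the cotangent bundle.

\begin{proposition}\label{P:periods}
The regular covectors have an atlas of holomorphic charts $\Phi$ with values in $H=H_{\mathbb Z}\otimes\bC\cong\bC^8$. The transition maps are integral linear maps preserving a real symplectic form $\langle\cdot,\cdot\rangle$. Put $h(X,Y)=i\langle X,\overline Y\rangle$.
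\begin{enumerate}
\item\label{I:liouville} We have $\theta=i\langle\Phi,d\Phi\rangle$, $\|t\|=h(\Phi,\Phi)$, and $\Phi(c^2t)=c\,\Phi(t)$.
\item\label{I:positive} Let $\delta_\tau$ be the derivative of $\Phi$ at $t$ in the direction $\tau$ of the cotangent fiber. The $\delta_\tau$ form a Lagrangian subspace $\Lambda$ containing $\Phi$, and
$$h(\delta_\tau,\delta_\tau)\geq\frac{\|\tau\|^2}{4\|t\|}.$$
\item\label{I:velocity} The tangent vector $\overline\Phi$ at $t$ projects to $v(t)$.
\end{enumerate}
\end{proposition}

By \eqref{I:positive}, $H=\Lambda\oplus\overline\Lambda$. This splitting is $h$-orthogonal, and $h$ is positive on $\Lambda$ and negative on $\overline\Lambda$.

\subsection{A residue computation.}
Let $\pi:\cS\to\cM$ be the universal cubic surface with its $27$ lines removed. Blowing up $e$ gives a del Pezzo surface of degree two, so $(S,e)\mapsto C_e$ identifies $\cS$ locally with $\cT_3$. We use this to regard holomorphic quadratic differentials on $C_e$ as covectors to $\cS$.

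\begin{lemma}\label{L:residue}
For a suitable $c_0$, we have $\pi^*t=q_{t,e}$ for all $(S,e)\in\cS$ and $t\in W_e$.
\end{lemma}

\begin{proof}
Every tangent vector to $\cS$ is given by a variation $\dot F=2z\dot Q+\dot G$ of \eqref{E:normal}, and then $\dot f=2Q\dot Q-x_1\dot G$. By the cup product formula of Carlson and Griffiths \cite{CG}, the pairing of $x_1L(\Omega/df)^2$ with this vector is a nonzero universal multiple of the residue of $x_1L\dot f$ with respect to $\partial f$. So it suffices to show
\begin{equation}\label{E:res}
\Res\begin{bmatrix}L\dot F\\ \partial F\end{bmatrix}=\pm\frac23\Res\begin{bmatrix}x_1L\dot f\\ \partial f\end{bmatrix}.
\end{equation}
Use subscripts for partial derivatives. Differentiating $f=(x_1z+Q)^2-x_1F$ and using Euler's relation gives
$$\begin{pmatrix}f_1\\ f_2\\ f_3\end{pmatrix}\equiv
\begin{pmatrix}-x_2/3&-x_3/3&2z/3+Q_1\\ -x_1&0&Q_2\\ 0&-x_1&Q_3\end{pmatrix}
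\begin{pmatrix}F_2\\ F_3\\ F_z\end{pmatrix}\pmod{F_1}.$$
The determinant is $J=\frac23x_1(x_1z+2x_1Q_1-Q)$. By the transformation law \cite[Chapter 5]{GH}, the left side of \eqref{E:res} is, up to sign, the residue of $L\dot FJ$ with respect to $(f_1,f_2,f_3,F_1)$. Since $F_1=z^2+2zQ_1+G_1$, integrating first in $z$ extracts the coefficient of $z$ in the remainder modulo $F_1$. This coefficient is
$$\tfrac23x_1L\big(-4x_1Q_1\dot Q+2\dot Q(2x_1Q_1-Q)+x_1\dot G\big)=-\tfrac23x_1L\dot f.\qedhere$$
\end{proof}

It follows that $q_{t,e}$ does not depend on the coordinates. By continuity this is also true when $e$ lies on a line.

\subsection{Periods and area.}
We recall Rauch's formula. Consider a holomorphic family of double covers $\widehat C\to C$, with $C$ marked at the branch points. Let $\omega$ be a family of anti-invariant holomorphic one-forms, with $\omega^2$ the pullback of $q$. With $\langle X,Y\rangle=\frac14\int_{\widehat C}X\wedge Y$ we have
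\begin{equation}\label{E:rauch}
h(\omega,\omega)=\int_C|q|,\qquad i\langle\omega,\nabla_\mu\omega\rangle=\int_Cq\mu .
\end{equation}
The second identity holds because the variation of $\omega$ along a Beltrami differential $\mu$ has $(0,1)$ part $\mu\omega$.

\begin{proof}[Proof of Propositions \ref{P:norm} and \ref{P:periods}]
\emph{Step 1: The charts.} Call $(t,e)$ \emph{admissible} if $t$ is regular and $e\in E_t$ is neither a flex of $E_t$ nor on a line of $S$. The restriction of $f$ to $L=0$ is the branch divisor of the projection of $E_t$ from $e$. For an admissible pair it consists of four distinct points, none on $x_1=0$. So $q_{t,e}$ has four simple zeros, and its other zeros have even order.

The double covers $\widehat C_e$ on which $q_{t,e}=\omega^2$ are therefore branched at four points, and locally form a smooth family. Their anti-invariant cohomology $H$ has dimension eight. Put $\Phi=[\omega]\in H$.

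By Lemma \ref{L:residue} and \eqref{E:rauch}, the pullback of $\theta$ to the nine dimensional manifold of admissible pairs is $i\langle\Phi,d\Phi\rangle$. Thus
\begin{equation}\label{E:symplectic}
d\theta(X,Y)=2i\langle d\Phi(X),d\Phi(Y)\rangle .
\end{equation}
The left side has rank eight, and its kernel is the direction in which only $e$ varies. Hence $d\Phi$ is surjective with the same kernel, and $\Phi$ descends to a local chart on the regular covectors. For fixed $t$ the admissible $e$ form a connected set, so two such charts differ by parallel transport and a sign. This gives the atlas and \eqref{I:liouville}. It also shows that $\int|q_{t,e}|$ is independent of the admissible point $e$.

\emph{Step 2: The norm.} The integral $\int|q_{t,e}|$ is continuous on the space of pairs with $e\in E_t$ off the lines, and the projection $(t,e)\mapsto t$ is open. By Step 1, the integral is therefore a continuous function $\|t\|$ of $t$ alone. It is defined unless $E_t$ is one of the $45$ unions of three lines.

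Two general covectors at $S$ lie in a common $W_e$ with $e$ off the lines, and $q_{t,e}$ is linear in $t\in W_e$. So the triangle inequality holds. Hence $\|\cdot\|$ is Lipschitz on fibers, locally uniformly in $S$, and extends to a continuous family of seminorms.

If $E_t$ is not a union of lines, choose distinct $e,e'\in E_t$ off the lines. The $L^1$ norm on an irreducible curve is differentiable at each nonzero differential, so $\|\cdot\|$ is differentiable at $t$ along $W_e$ and along $W_{e'}$. These subspaces span, so by convexity it is differentiable at $t$.

\emph{Step 3: Points on lines.} Let $e\in S$ be arbitrary, and approximate it by points $e_k$ off the lines, with converging coordinates. The norm on $W_{e_k}$ is $\int|L(x)|/|x|\,d\nu_k$ for a positive measure $\nu_k$ on $C_{e_k}\subset\bP^2$. These measures have bounded mass, since the norms converge, and they converge away from the nodes of $C_e$. Taking a weak limit gives
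$$\|t\|=\int_{C_e}|q_{t,e}|+\sum_{\text{nodes }n}c_n|L(n)|\qquad(t\in W_e)$$
with $c_n\geq0$. We have $L(n)=0$ exactly when $E_t$ contains the line corresponding to $n$. By Step 2, the left side is differentiable at a general such $t$. All summands are convex, so $c_n=0$.

The formula for $\|t\|$ now holds for every $e\in E_t$. It shows that $\|\cdot\|$ is a norm, and the argument of Step 2 gives differentiability at every $t\neq0$. Any two nonzero covectors $t,t'$ at $S$ lie in a common $W_e$. If $\|t+t'\|=\|t\|+\|t'\|$, then $L'/L$ is nonnegative, hence constant, on a component of $C_e$ that is not a line. So $t'$ is a positive multiple of $t$. This proves Proposition \ref{P:norm}.

\emph{Step 4: The fibers.} Cotangent fibers are Lagrangian, and $\delta_t=\Phi/2$. A general $\tau$ lies in $W_e$ for an admissible $(t,e)$. Then $\delta_\tau$ is the class of the holomorphic form $q_{\tau,e}/(2\omega)$, and Cauchy--Schwarz gives
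$$h(\delta_\tau,\delta_\tau)=\frac14\int_{C_e}\frac{|q_{\tau,e}|^2}{|q_{t,e}|}\geq\frac{\|\tau\|^2}{4\|t\|}.$$
By continuity, \eqref{I:positive} holds for all $\tau$. Finally, if $\overline\Phi$ projects to $w$, then \eqref{E:symplectic} gives $\tau(w)=2h(\delta_\tau,\Phi)$. The real part of this is the derivative of the norm in the direction $\tau$. So $w=v(t)$.
\end{proof}

\section{The metric is complete}

\subsection{Main result.}
The planes through a line $m\subset S$ define a conic bundle $S\to\bP^1$ with five singular fibers. This gives $27$ holomorphic maps $p_m:\cM\to\cM_{0,5}$, whose coordinates are Cayley's cross-ratios; compare \cite{Nar}.

\begin{proposition}\label{P:complete}
Each $p_m$ is $1$-Lipschitz for the Teichm\"uller metric on $\cM_{0,5}$. The Finsler metrics on $\cM$ and $\cT$ are complete.
\end{proposition}

\subsection{Forgetful maps.}
For $(S,e)\in\cS$, the plane spanned by $m$ and $e$ gives a sixth point of $\bP^1$. This defines $P:\cS\to\cM_{0,6}$. The six points mark the singular fibers of the induced conic bundle on the blowup of $S$ at $e$. The sixth fiber projects to a pair of distinct bitangents $x_1L=0$ of $C_e$, where $L$ is the equation of that plane.

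We use the following classical fact; see \cite[Section 5]{Bru} and \cite[Chapter 6]{Dol}. The Prym variety of the unramified double cover $\sqrt{L/x_1}$ of $C_e$ is isomorphic, as a principally polarized abelian variety, to the Jacobian of the genus two curve $D$ branched over these six points.

\begin{proof}[Proof of Proposition \ref{P:complete}]
Suppose $E_t$ is the union of $m$ and a smooth conic, and choose $e\in E_t$ off the lines. Near $(S,e)$, the fact above identifies $H^1_-(\widehat C_e,\bR)$ and $H^1(D,\bR)$ as variations of Hodge structure. (There are only countably many integral identifications, so one of them works on a whole neighborhood.) Rescale the identification so that it preserves $\langle\cdot,\cdot\rangle$.

The form $\sqrt{q_{t,e}}$ corresponds to a holomorphic form on $D$, whose square descends to a covector $\eta$ to $\cM_{0,6}$. Applying \eqref{E:rauch} to both double covers gives
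$$\pi^*t=P^*\eta,\qquad\|t\|=\|\eta\|.$$
Along the fiber of $\pi$ only the sixth point moves, and its derivative is nonzero. So $\eta$ has no pole there, and $t=p_m^*\eta$. These $t$ are dense in a two dimensional subspace. Hence $p_m^*$ is an isometric embedding of cotangent spaces, and $p_m$ is $1$-Lipschitz.

Since $\cM_{0,5}$ is complete, it remains to show that the product of the $p_m$ is proper. View $S$ as the blowup of $P_1,\ldots,P_6\in\bP^2$, with $P_1,\ldots,P_4$ the standard frame. The $27$ conic bundles include the pencil of lines through each $P_i$ and the pencil of conics through $P_1,\ldots,P_4$.

Take a sequence along which every $p_m$ converges, and pass to a subsequence so that $P_5$ and $P_6$ converge. The pencils at $P_1,P_2,P_3$ keep the coordinate ratios of $P_5$ and $P_6$ away from $0,1,\infty$. So the limits avoid the six lines of the frame. The pencils at $P_1,\ldots,P_4$ show that the two limits are distinct and not collinear with a point of the frame. The pencil of conics shows that the six limit points are not on a conic. So the subsequence converges in $\cM$.
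\end{proof}

\section{Generic leaves are sections}

\subsection{Main result.}
The level sets of $\Re\Phi$ foliate the regular part of $\cQ$. Call a regular covector, or its leaf, \emph{generic} if $\Re\Phi$ is nonzero on every nonzero integral anti-invariant homology class. Generic covectors are dense in $\cQ$.

\begin{theorem}\label{T:HM}
Every generic leaf projects diffeomorphically onto $\cT$. If $\sigma:\cT\to\cQ$ is the resulting section, then $-\frac12\log\|\sigma\|$ is $1$-Lipschitz.
\end{theorem}

\subsection{Singular plane sections.}
A singular reduced plane cubic has singularities of type $A_1$ or $A_2$ if it is irreducible, and $2A_1$, $A_3$, $3A_1$ or $D_4$ if it contains a line. A \emph{stratum} of $\cQ$ is the set of covectors of one of these types, or the set of regular covectors.

Let $t_0$ lie in a singular stratum $\Sigma$. The product of the miniversal deformation spaces of the singularities of $E_{t_0}$ is $\mathfrak h/W$, where $W$ is the Weyl group of the same type. The discriminant is the image of the root hyperplanes \cite{AGV}. We obtain a holomorphic map
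\begin{equation}\label{E:rho}
\rho:(\cQ,t_0)\to(\mathfrak h/W,0)
\end{equation}
with $\Sigma=\rho^{-1}(0)$ locally, under which the singular covectors are the preimage of the discriminant.

The singular scheme of $E_{t_0}$ has length at most four, so it imposes independent conditions on cubics. Hence $\rho$ is a submersion and $\Sigma$ is smooth. Since $S$ is smooth, a direction in the cotangent fiber is tangent to $\Sigma$ exactly when its linear form vanishes on the singular scheme. Singular plane cubics of a given type are projectively equivalent, so $\pr|_\Sigma$ has constant rank. Its fibers are thus complex submanifolds.

\begin{lemma}\label{L:Psi}
There is a neighborhood $U$ of $t_0$ in $\cQ$ and a holomorphic map $\Psi:U\to\bC^k$ with the following properties.
\begin{enumerate}
\item\label{I:lin} Near each regular covector, the components of $\Psi$ are real linear combinations of period coordinates.
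\item\label{I:imm} The restriction of $(\pr,\Re\Psi)$ to $\Sigma\cap U$ is a smooth embedding.
\item\label{I:smooth} The restriction of $v$ to $\Sigma\cap U$ is smooth.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_0$ be a general point of $E_{t_0}$ if this curve is irreducible, and a general point of a line in it otherwise. Then $e_0$ is not parabolic. Indeed, a node of a plane section is not a parabolic point. At a cusp the parabolic curve is smooth, so it cannot contain the cuspidal branch. On a line, the parabolic points are the critical points of the restricted Gauss map, which is nonconstant.

Consider pairs $(t,e)$ near $(t_0,e_0)$ with $t\in\Sigma$ and $e\in E_t$. The normalizations of the $C_e$ form a smooth family. We claim that $q_{t,e}$ is holomorphic on them, with zeros of constant orders.

In the irreducible case $C_e$ is smooth. The factor $x_1$ contributes two double zeros, and $L$ contributes further zeros of orders $(2,1,1)$ or $(3,1)$.

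In the reducible case $C_e$ has one node, at $x_1=L=0$. The line $x_1=0$ is transverse to both branches and is tangent to $C_e$ at one other point. The zeros of $x_1L$ cancel the double poles of $(\Omega/df)^2$ over the node. The remaining two zeros of $L$ are the branch points of the projection of the residual conic from $e$. Whether these coincide with each other or with the node depends only on the type of $E_t$. This proves the claim.

On the normalized double cover $\sqrt{q_{t_0,e_0}}$, which may be disconnected, choose loops that generate homology and avoid the zeros and the node. These loops persist for all pairs $(t,e)$ near $(t_0,e_0)$ with $e\in E_t$. Let $\Psi$ be the periods of $\sqrt{q_{t,e}}$ along them. At admissible pairs these are real combinations of period coordinates. Admissible pairs are dense, so $\Psi$ is independent of $e$, and \eqref{I:lin} holds.

By Proposition \ref{P:norm} and the bilinear relations, on $\Sigma$ we have $\|t\|=i\langle\Psi,\overline\Psi\rangle_0$ for a constant real skew form $\langle\cdot,\cdot\rangle_0$. By Proposition \ref{P:periods}\eqref{I:positive}, on a small open subset of a cotangent fiber the function $\|t\|-\epsilon|t|^2$ is plurisubharmonic off a hypersurface, for a Hermitian norm $|\cdot|$ and small $\epsilon>0$. It is continuous, so it is plurisubharmonic across the hypersurface too. Restricting to a fiber of $\pr|_\Sigma$ gives
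$$i\big\langle d\Psi(X),\overline{d\Psi(X)}\big\rangle_0>0$$
for every nonzero $X$ tangent to that fiber. So $d\Psi(X)$ is not purely imaginary. This proves \eqref{I:imm}, after shrinking $U$.

For $\tau\in W_e$ we have
$$\tau(v(t))=\int q_{\tau,e}\,\frac{\overline{q_{t,e}}}{|q_{t,e}|}.$$
Trivialize the family of normalizations smoothly, using coordinates with $q_{t,e}=w^j\,dw^2$ near the zeros and near the points over the node. The differential $q_{\tau,e}$ has at most simple poles at the latter points, so we may differentiate under the integral. Doing this for two choices of $e_0$ proves \eqref{I:smooth}.
\end{proof}

\begin{lemma}\label{L:nolimit}
A path in a generic leaf cannot converge to a singular covector $t_0\in\cQ$.
\end{lemma}

\begin{proof}
Choose $e_0$ as in the previous proof.

Suppose first that $E_{t_0}$ contains a line. At least one branch at the node of $C_{e_0}$ is transverse to $L=0$, and on this branch $q_{t_0,e_0}$ has neither a zero nor a pole. A small loop around the node on this branch has two closed lifts $\alpha',\alpha''$, both of period zero. As before, the period $a$ of $\alpha'-\alpha''$ is a holomorphic function of $t$ near $t_0$, and $a(t_0)=0$.

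For a nearby admissible pair, the loop is the vanishing cycle of an irreducible nodal curve, so it does not separate $C_e$. Its complement contains branch points, so $\alpha'\cup\alpha''$ does not separate $\widehat C_e$. Thus $\alpha'-\alpha''$ is a nonzero anti-invariant class. Along the tail of the path $\Re a$ is then a nonzero constant, a contradiction.

Now suppose that $E_{t_0}$ is irreducible. Along the tail of the path, choose admissible points $e$ converging continuously to $e_0$. Two or three simple zeros of $q_{t,e}$ come together inside a fixed disc containing no other zeros. Let $w$ be the sum of $\int|\Re\omega|$ over the flat geodesics joining pairs of these zeros. It is continuous along the path and tends to zero.

Each of these geodesics is a chain of saddle connections between distinct simple zeros. The preimage of such a saddle connection is a nonseparating closed curve with anti-invariant class. By genericity $w>0$. Moreover, $2w$ lies in the countable group of real periods of the leaf. Hence $w$ is constant, a contradiction.
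\end{proof}

\subsection{Conclusion of the proof.}

\begin{proof}[Proof of Theorem \ref{T:HM}]
The tangent space to a leaf is $iH_\bR$. It meets $\Lambda$ trivially, since $h(X,X)=0$ for imaginary $X$. So $\pr$ is a local diffeomorphism on leaves. For imaginary $X$ we have $h(X,\Phi)=-\overline{\theta(X)}$. Thus on a leaf we get the analogue of Gardiner's formula,
\begin{equation}\label{E:gardiner}
d\|t\|=-2\Re\theta .
\end{equation}
This gives the Lipschitz bound. Since $\cT$ is simply connected, it remains to lift smooth paths to a generic leaf.

Suppose a path $[0,1]\to\cT$ has a lift on $[0,1)$ that does not extend. By \eqref{E:gardiner}, the norm of the lift is bounded above and away from zero. So its set $K$ of accumulation points at time $1$ is a nonempty compact subset of one fiber of $\cQ$. No point of $K$ is regular, since a foliation chart at such a point would extend the lift.

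Choose $t_0\in K$ such that $E_{t_0}$ has the least total Milnor number, and let $\Sigma$ be its stratum. Take a small closed ball $B\subset U$ about $t_0$, with $U$ as in Lemma \ref{L:Psi}. The other types occurring near $t_0$ have smaller total Milnor number, so $K\cap B\subset\Sigma$.

If the lift leaves $B$ at times arbitrarily close to $1$, then it contains arcs in $B$ that start at points converging to $t_0$ and end on $\partial B$. The function $\Re\Psi$ is constant on each arc. In the limit we find $t_1\in K\cap\partial B$ with $\Re\Psi(t_1)=\Re\Psi(t_0)$. This contradicts Lemma \ref{L:Psi}\eqref{I:imm}. Since $B$ was arbitrarily small, the lift converges to $t_0$. This contradicts Lemma \ref{L:nolimit}.
\end{proof}

\section{The action is globally defined}

\subsection{Main result.}
Identify $\bR^2$ with $\bC$. Period coordinates give a local action of $GL^+(2,\bR)$ on the regular covectors. Each element of this group is uniquely of the form $w\mapsto c(w+\zeta\overline w)$ with $c\in\bC^*$ and $\zeta\in\bD$.

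\begin{theorem}\label{T:action}
The local action extends uniquely to a continuous action on $\cQ$, and this action preserves strata. Let $t_\zeta$ be the image of $t$ under $w\mapsto w+\zeta\overline w$, and put $\phi_t(\zeta)=\pr(t_\zeta)$. Then $t_\zeta$ is holomorphic in $\zeta$, and
\begin{equation}\label{E:disc}
\|t_\zeta\|=(1-|\zeta|^2)\|t\|,\qquad\phi_t'(\zeta)=\frac{v(t_\zeta)}{1-|\zeta|^2}.
\end{equation}
\end{theorem}

\subsection{Generic discs and their limits.}
Let $t$ be generic. The subgroup fixing real parts is generated by the vector fields $i\Re\Phi$ and $i\Im\Phi$, which are tangent to the leaf of $t$. By Proposition \ref{P:periods}, their projections have bounded length. By Theorem \ref{T:HM} and Proposition \ref{P:complete}, they are complete on the leaf. So this simply connected subgroup acts on the leaf.

Every element of $GL^+(2,\bR)$ is a complex scalar times an element of this subgroup. Hence $t_\zeta$ is defined and regular for all $\zeta\in\bD$, with periods $\Phi_\zeta=\Phi+\zeta\overline\Phi$. Formula \eqref{E:disc} follows from Proposition \ref{P:periods} and the identity
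$$\frac{d\Phi_\zeta}{d\zeta}=\frac{\overline{\Phi_\zeta}-\overline\zeta\,\Phi_\zeta}{1-|\zeta|^2}.$$

Now let $t\in\cQ$ be arbitrary, and take generic covectors $t^k\to t$. By \eqref{E:disc}, completeness and Montel's theorem, a subsequence of the maps $\zeta\mapsto t^k_\zeta$ converges to a holomorphic map $u:\bD\to\cQ$. We call $u$ a \emph{limit disc} through $t$. It satisfies \eqref{E:disc}, because $v$ is continuous.

\begin{lemma}\label{L:stratum}
A limit disc lies in a single stratum.
\end{lemma}

\begin{proof}
It suffices to show that the preimage of each stratum is open. This is clear for the regular stratum. Suppose $u(\zeta_0)$ is singular, and let $\rho$ be the map \eqref{E:rho} at that point. On a small disc about $\zeta_0$, the maps $\rho(t^k_\zeta)$ avoid the discriminant. So they lift to uniformly bounded holomorphic maps to $\mathfrak h$, which we may assume converge. Each root is nowhere zero on these lifts, and vanishes at $\zeta_0$ on their limit. By Hurwitz's theorem it vanishes identically on the limit. Thus $\rho\circ u=0$ near $\zeta_0$.
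\end{proof}

\begin{lemma}\label{L:onedisc}
There is only one limit disc through each $t\in\cQ$.
\end{lemma}

\begin{proof}
If $t$ is regular, a limit disc is determined near $0$ by its periods. Otherwise let $u_1,u_2$ be two limit discs. They lie in the stratum $\Sigma$ of $t$. Passing to the limit in Lemma \ref{L:Psi}\eqref{I:lin} gives
$$\Psi(u_1(\zeta))=\Psi(t)+\zeta\overline{\Psi(t)}=\Psi(u_2(\zeta))$$
near $0$. Put $\phi_j=\pr\circ u_j$ and work in local coordinates. By Lemma \ref{L:Psi}\eqref{I:imm}, we have $|u_1-u_2|\leq C|\phi_1-\phi_2|$. By Lemma \ref{L:Psi}\eqref{I:smooth} and \eqref{E:disc}, it follows that $|\phi_1'-\phi_2'|\leq C'|\phi_1-\phi_2|$. Gronwall's inequality gives $\phi_1=\phi_2$, and hence $u_1=u_2$, near $0$. The identity theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:action}]
Define $t_\zeta$ by the unique limit disc through $t$. Uniqueness of limits shows that $(t,\zeta)\mapsto t_\zeta$ is continuous. For $g(w)=c(w+\zeta\overline w)$, put $gt=c^2t_\zeta$.

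If $t$ is regular, then so is every $gt$, and $g\mapsto gt$ is linear in period coordinates. The identity $(gg')t=g(g't)$ then holds for $g$ near the identity, and so for all $g$ by real analyticity. By continuity it holds on all of $\cQ$.
\end{proof}

By uniqueness the action commutes with deck transformations, so it descends to the nonzero cotangent vectors of $\cM$.

\section{Geodesics exist and are unique}\label{S:unique}

\subsection{A Schwarz lemma.}

\begin{lemma}\label{L:schwarz}
The Finsler metric on $\cT$ is the Kobayashi metric.
\end{lemma}

\begin{proof}
Every unit vector is $\phi_t'(0)$ for some $t$. So it suffices to show that $\|\psi'(0)\|\leq1$ for every nonconstant holomorphic map $\psi$ from a neighborhood of $\overline\bD$ to $\cT$.

Choose equations for the cubic surfaces holomorphically along $\psi$. Let $\Delta(t)$ be the discriminant of $E_t$, a holomorphic function of degree $12$ on the fibers. For $\epsilon>0$ and $t$ a nonzero covector at $\psi(\zeta)$, put
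$$V=\log|t(\psi'(\zeta))|+\epsilon\log|\Delta(t)|-(1+12\epsilon)\log\|t\|+\log(1-|\zeta|^2).$$
This is invariant under scaling $t$. It attains its maximum at some $(\zeta_0,t_0)$ with $t_0$ regular and $t_0(\psi'(\zeta_0))\neq0$.

Since $H=\Lambda\oplus\overline\Lambda$, we can extend $t_0$ to a local holomorphic section along $\psi$ whose periods have derivative $X\in\overline\Lambda$ at $\zeta_0$. Then $h(X,\Phi)=0$. Also $t_0(\psi')=h(\Phi,\overline X)$, so Cauchy--Schwarz on $\Lambda$ gives
$$-\partial_\zeta\partial_{\overline\zeta}\log\|t\|=\frac{h(\overline X,\overline X)}{\|t_0\|}\geq\frac{|t_0(\psi')|^2}{\|t_0\|^2}\qquad\text{at }\zeta_0.$$
The first two terms of $V$ are harmonic along the section, and $\partial_\zeta\partial_{\overline\zeta}V\leq0$ at the maximum. Therefore $(1-|\zeta_0|^2)|t_0(\psi')|\leq\|t_0\|$. It follows that $V\leq\epsilon\sup\log(|\Delta(t)|/\|t\|^{12})$ everywhere. Letting $\epsilon\to0$ gives $|t(\psi'(0))|\leq\|t\|$ for all regular $t$, and so for all $t$.
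\end{proof}

\subsection{Proof of Theorem \ref{T:main1}.}
Completeness is Proposition \ref{P:complete}. We prove the other claims in turn.

\para{Each $\phi_t$ is a complex geodesic.}
Let $t$ be generic. For real $r\in(-1,1)$ the covector $(1+r)^{-2}t_r$ has periods $(\Phi+r\overline\Phi)/(1+r)$. So it lies in the leaf of $t$, and its norm is $\frac{1-r}{1+r}\|t\|$. Thus the $1$-Lipschitz function of Theorem \ref{T:HM} equals $\frac12\log\frac{1+r}{1-r}$ plus a constant at $\phi_t(r)$. Together with \eqref{E:disc}, this shows that $\phi_t$ is an isometric embedding on the real diameter. By continuity the same holds for every $t$.

Precomposing $\phi_t$ with an automorphism of $\bD$ gives $\phi_{gt}$ for some $g\in GL^+(2,\bR)$. Hence $\phi_t$ is an isometric embedding on all of $\bD$.

\para{The exponential map is a homeomorphism.}
Let $g_s=\operatorname{diag}(e^s,e^{-s})$. For a unit covector $t$ at $x$, the path $\pr(g_st)=\phi_t(\tanh s)$ is a unit speed minimizing geodesic with velocity $v(g_st)$. Define $\exp_x(st)=\pr(g_st)$ for $s\geq0$. This map $T_x^*\cT\to\cT$ is continuous and proper.

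Suppose $\exp_x(st)=\exp_x(st')=y$ with $s>0$. Follow the first geodesic to $y$ and continue along the second. The resulting path is minimizing. In a continuous, strictly convex Finsler metric a minimizing path has no corner, since a corner can be cut. So $v(g_st)=v(g_st')$. This gives $g_st=g_st'$, and hence $t=t'$.

Thus $\exp_x$ is injective. By invariance of domain it is open, and by properness its image is closed. So it is a homeomorphism. In particular any two points lie on a complex geodesic.

\para{Uniqueness.}
Suppose $d(x,z)+d(z,y)=d(x,y)$. The geodesics just constructed from $x$ to $z$ and from $z$ to $y$ meet without a corner, so they are parts of one orbit of $g_s$. Hence there is only one minimizing path from $x$ to $y$. Any complex geodesic through $x$ and $y$ contains this path. By the identity theorem it is unique up to automorphisms of $\bD$.

\para{Comparison with known spaces.}
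We use an observation going back to Royden \cite{Roy}. Let $q,q'$ be integrable quadratic differentials on a curve, with $q\neq0$. Suppose $q$ has a multiple zero at a point where $q'$ does not vanish. Then $c\mapsto\int|q+cq'|$ is not $C^2$ near $0$. Indeed, its Laplacian is $\int|q'|^2/|q+cq'|$, which tends to infinity as $c\to0$ by Fatou's lemma.

So our norm is not $C^2$ where $E_t$ is an irreducible nodal cubic, and $\cT$ is not a ball. Bounded symmetric domains of higher rank are excluded by strict convexity.

Suppose $\cT$ is biholomorphic to a totally geodesic submanifold $N\subset\cT_{g,n}$, and let $X\in N$ correspond to $S$. The Kobayashi metric of $N$ is the restricted Teichm\"uller metric. The differentials on $X$ generating Teichm\"uller discs in $N$ form, with zero, a four dimensional vector space $Z$ \cite[Proposition 3.1]{BS}. Restriction maps $Z$ isometrically onto $T_X^*N\cong T_S^*\cT$.

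The linear system $Z$ maps $X$ onto a nondegenerate curve in $\bP^3$. By the observation above, the norm is not $C^2$ at general points of the dual surface of this curve. On the other hand, by Proposition \ref{P:periods} the norm is real analytic away from $S^\vee$. So the two dual surfaces coincide. By biduality the curve equals the surface $S$, which is absurd. \qed

\section{The geodesic flow is ergodic}

We now prove Theorem \ref{T:main2}. The action and part \eqref{I:strata} are given by Theorem \ref{T:action}, and Section \ref{S:unique} identifies the projections of the orbits. In this section we work over $\cM$.

\subsection{Finite volume.}
By \eqref{E:symplectic}, Liouville volume is a constant multiple of Lebesgue measure in period coordinates. So it is $SL(2,\bR)$ invariant, as is the measure it induces on the unit cotangent bundle.

Using a normal crossing compactification, cover $\cM$ by finitely many half-size polydiscs inside charts $(\bD^*)^j\times\bD^{4-j}\subset\cM$. On each chart the Kobayashi metric of $\cM$ is at most the product Poincar\'e metric. So our unit cotangent balls lie inside those of the Poincar\'e metric. A half-size polydisc has finite Poincar\'e volume. Hence $\{\|t\|\leq1\}$ has finite Liouville volume.

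\subsection{Contraction.}
At a regular covector, write a real class as $Y=\delta+\overline\delta$ with $\delta\in\Lambda$, and put $|Y|^2=h(\delta,\delta)$. Applied to real and imaginary parts, this defines a Riemannian metric on the regular locus.

\begin{lemma}\label{L:contract}
If $Y$ is a flat real class that is not a multiple of $\Im\Phi$, then $\frac{d}{ds}\log|Y|<1$ along the flow $g_s$.
\end{lemma}

\begin{proof}
The flow has velocity $\overline\Phi$. Since $Y$ is constant, the derivative $\delta'$ is imaginary. Hence
$$\frac{d}{ds}|Y|^2=2\Re h(\delta',\delta)=2\Re\, i\langle\delta',\delta\rangle .$$
As $\Lambda$ is Lagrangian, $\langle\delta',\delta\rangle$ may be computed using any $\Lambda$-valued extension of $\delta$.

Write $\delta=\delta_\tau$, and extend it as the Hamiltonian vector field of a holomorphic function pulled back from $\cM$. This field is vertical and constant on each fiber. Period coordinates are Darboux coordinates, so $\langle\nabla_X\delta,Z\rangle$ is symmetric in $X$ and $Z$. Therefore
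$$i\langle\delta',\delta\rangle=i\langle\nabla_\delta\delta,\overline\Phi\rangle=h(\nabla_\delta\delta,\Phi).$$
For real $r$ we then have
$$2|Y|^2-\frac{d}{ds}|Y|^2=2h(\delta,\delta)-2\Re h(\nabla_\delta\delta,\Phi)=\frac{d^2}{dr^2}\Big|_{r=0}\|t+ir\tau\| .$$
Choose $e$ with $t,\tau\in W_e$. By Proposition \ref{P:norm} and Fatou's lemma, the right side is at least $\int|q_{t,e}|\,(\Re(q_{\tau,e}/q_{t,e}))^2$. This is positive unless $\tau\in i\bR t$, that is, unless $Y\in\bR\Im\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}\eqref{I:ergodic}]
The regular unit covectors form a connected open set of full measure. On it, call the local level sets of $\Re\Phi$ stable and those of $\Im\Phi$ unstable. A stable tangent vector is $iY$ with $\langle\Re\Phi,Y\rangle=0$, and $g_s$ sends it to $ie^{-s}Y$. If $Y\neq0$, then $Y$ is not a multiple of $\Im\Phi$, because $2\langle\Re\Phi,\Im\Phi\rangle=1$.

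By Lemma \ref{L:contract}, stable vectors shrink monotonically, at a rate bounded below on compact sets. By Poincar\'e recurrence they tend to zero along almost every orbit. By Fubini's theorem and dominated convergence, the length of almost every short stable segment tends to zero. The same holds for unstable segments in backward time, by the symmetry $\Phi\mapsto i\Phi$.

Hopf's argument now applies. The Birkhoff average of a compactly supported continuous function on the regular locus is almost everywhere constant along stable leaves, unstable leaves and flow lines. These three foliations are smooth and their tangent spaces span. So the average is locally constant almost everywhere, and hence constant.
\end{proof}

\subsection{Algebraic geodesics.}

\begin{proof}[Proof of Theorem \ref{T:main2}\eqref{I:curves}]
Let $Z_d$ be the set of regular $t$ such that, for some admissible $e$, the form $\omega$ on $\widehat C_e$ is pulled back from an elliptic curve by a map of degree $d$. The family \eqref{E:q} and the relevant Hurwitz spaces are algebraic, so $Z_d$ is a constructible cone. In period coordinates it lies in a countable union of two dimensional subspaces defined over $\mathbb Q$. So $\dim Z_d\leq2$.

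Covectors with periods in $\mathbb Q+i\mathbb Q$ are dense. On the orbit of such a covector the periods of $\omega$ always form a lattice, so the orbit lies in $\bigcup_dZ_d$. By Baire's theorem and analyticity, it lies in the Zariski closure of a single $Z_d$. This cone projects into an algebraic curve.
\end{proof}

\section{The proof of Corollary \ref{C:flex} and open questions}

\subsection{Symmetric cubic surfaces.}

\begin{proof}[Proof of Corollary \ref{C:flex}]
A group $\Gamma$ of automorphisms of $S$ acts on $\cM$ by changing markings, and this action lifts to an action on $\cT$ fixing a point over $S$. The fixed set $\cT^\Gamma$ is a complex submanifold. By the uniqueness proved in Section \ref{S:unique}, it contains the minimizing path, and so the complex geodesic, through any two of its points. In particular it is contractible, and it is the universal cover of the moduli orbifold of deformations of $(S,\Gamma)$.

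Surfaces with an Eckardt point are those of the form $x_1z^2+G(x)$, with the involution $z\mapsto-z$. Such a surface is smooth exactly when $G=0$ is a smooth cubic transverse to the line $x_1=0$. Giving this cubic and line is the same as giving a genus one curve with three unordered points. So the fixed set of the involution is biholomorphic to $\cT_{1,3}$. Being totally geodesic, it carries its own Kobayashi metric, which is the Teichm\"uller metric.

Now let $S_3$ act by exchanging two coordinates $u,w$ and by multiplying them by inverse cube roots of unity. The smooth invariant cubics form the two dimensional family
$$u^3+w^3+uw\,\ell(x,y)+g(x,y),$$
with $\ell$ linear and $g$ cubic. Substituting $u=s+z$ and $w=s-z$ gives
$$(6s-\ell)z^2+G,\qquad G=2(s+\ell/3)^2(s-\ell/6)+g+\ell^3/27 .$$
The three marked points of $G=0$ lie on the line $s=\ell/6$. Their sum is linearly equivalent to a fiber of the degree three projection to $(x:y)$. By the formula for $G$, each of them is cocritical: the other two points of its fiber coincide. These are the conditions defining the flex locus, which is an irreducible surface \cite{MMW}. So it is the image of the totally geodesic surface $\cT^{S_3}\subset\cT_{1,3}$.
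\end{proof}

\subsection{Open questions.}
The metaconjecture of \cite{AHW} can now be tested on $\cT$. We mention three questions that are not addressed here.

\begin{question}
Is every orbit closure for the action in Theorem \ref{T:main2} an algebraic variety?
\end{question}

\begin{question}
Is every proper totally geodesic submanifold of $\cT$ of dimension at least two the fixed set of a finite group?
\end{question}

\begin{question}
Is there a topological object on a cubic surface that corresponds to a leaf in Theorem \ref{T:HM}, as a measured foliation does for a Riemann surface?
\end{question}

\begin{thebibliography}{EMMW}

\bibitem[ACT1]{ACT1} D. Allcock, J. Carlson and D. Toledo, \emph{The complex hyperbolic geometry of the moduli space of cubic surfaces}, J. Algebraic Geom. 11 (2002).

\bibitem[ACT2]{ACT2} D. Allcock, J. Carlson and D. Toledo, \emph{Orthogonal complex hyperbolic arrangements}, Contemp. Math. 312 (2002).

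\bibitem[AJ]{AJ} P. Apisa and L. Jia, \emph{Contractive orbit closures and the classification of totally geodesic submanifolds of Teichm\"uller space}, arXiv:2612.29359.

\bibitem[AHW]{AHW} F. Arana-Herrera and A. Wright, \emph{The geometry of totally geodesic subvarieties of moduli spaces of Riemann surfaces}, arXiv:2412.16330.

\bibitem[AGV]{AGV} V. Arnold, S. Gusein-Zade and A. Varchenko, \emph{Singularities of differentiable maps, II}, Birkh\"auser, 1988.

\bibitem[BS]{BS} F. Benirschke and C. Serv\'an, \emph{Isometric embeddings of Teichm\"uller spaces are covering constructions}, Adv. Math. 452 (2024).

\bibitem[Bru]{Bru} N. Bruin, \emph{The arithmetic of Prym varieties in genus 3}, Compos. Math. 144 (2008).

\bibitem[CG]{CG} J. Carlson and P. Griffiths, \emph{Infinitesimal variations of Hodge structure and the global Torelli problem}, Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, 1980.

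\bibitem[CZ]{CZ} S. Casalaina-Martin and Z. Zhang, \emph{The moduli space of cubic surface pairs via the intermediate Jacobians of Eckardt cubic threefolds}, J. Lond. Math. Soc. 104 (2021).

\bibitem[Dol]{Dol} I. Dolgachev, \emph{Classical algebraic geometry: a modern view}, Cambridge University Press, 2012.

\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. 33 (2020).

\bibitem[For]{For} G. Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem[GH]{GH} P. Griffiths and J. Harris, \emph{Principles of algebraic geometry}, Wiley, 1978.

\bibitem[HM]{HM} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem[Jia]{Jia} L. Jia, \emph{Totally geodesic submanifolds of Teichm\"uller space in complex dimension at least three}, arXiv:2609.15602.

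\bibitem[Lam]{Lam} Y. H. J. Lam, \emph{Invariant subvarieties, reflection groups, and non-abelian Hodge theory}, arXiv:2612.23333.

\bibitem[Mas]{Mas} H. Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).

\bibitem[Nar]{Nar} I. Naruki, \emph{Cross ratio variety as a moduli space of cubic surfaces}, Proc. London Math. Soc. 45 (1982).

\bibitem[Roy]{Roy} H. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Ann. of Math. Studies 66 (1971).

\bibitem[Vee]{Vee} W. Veech, \emph{The Teichm\"uller geodesic flow}, Ann. of Math. 124 (1986).

\end{thebibliography}

\end{document}
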